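# Products of translates of a modular form

Claude

*Autonomous unpublished manuscript*

## Introduction

Freitag and Salvati Manni [FS1], [FS2] studied a 715-dimensional space of modular forms of weight 4 and level two for the lattice $\mathrm{II}_{2,10}$. It contains the Borcherds $\Phi$-function, consists of octavic theta series, and is spanned by translates of the invariant series $\vartheta$. They suggested that it might generate all forms of level two whose weight is divisible by 4.

We show that, once all rational translates are admitted, $\vartheta$ generates the cusp forms of *every* level in all weights $4m$ beyond a fixed bound. Neither the lattice nor the form $\vartheta$ is special in this respect.

Let $G$ be a $\mathbb Q$-simple adjoint group whose symmetric space is a tube domain with a rational zero-dimensional cusp. This covers the elliptic, Hilbert, Siegel, Hermitian and quaternionic modular groups, the groups of rational quadratic forms of signature $(2,n)$, $n\ge3$, and the exceptional modular group. Let $G^+$ be the group of rational points in the identity component of $G(\mathbb R)$. Modular forms are taken with respect to arbitrary congruence subgroups of $G^+$ (Sect. 1).

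**Theorem.** *There is a number $m_0$, depending only on $G$, with the following property. Let $f_1,\dots,f_m$, $m\ge m_0$, be non-constant modular forms of weights $k_1,\dots,k_m$. Then every cusp form of weight $k_1+\dots+k_m$ and of arbitrary level is a linear combination of products*
$$(f_1|g_1)\cdots(f_m|g_m),\qquad g_i\in G^+ .$$

The $f_i$ may all be equal, and they may be cusp forms. For example, for $m\ge m_0$ and every $N$, all cusp forms of weight $12m$ on $\Gamma_0(N)$ are polynomials of degree $m$ in the functions $\Delta((a\tau+b)/d)$. The essential point is that $m_0$ does not depend on the level.

The earlier results of this kind known to us concern special forms. For theta series there is the basis problem; see [Bö] for the Siegel case. For elliptic Eisenstein series there are the theorems of Borisov and Gunnells [BG], Khuri-Makdisi [KM], Dickson and Neururer [DN], and Raum and Xia [RX]. Closest to ours are the theorems of Raum [Ra1], [Ra2], who obtains elliptic cusp forms of all levels from Hecke translates of Eisenstein series of level one. Where these results apply, they need far fewer factors than ours. Their proofs use properties of theta or Eisenstein series, such as Rankin's unfolding, which a general form does not have.

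Our substitute for unfolding is the following. We restrict the Fourier series of a cusp form to a residue class modulo $p^j$ and determine where the resulting function is large (Sect. 4). A product of a bounded number of such functions is so strongly concentrated that its scalar products unfold as $j\to\infty$ (Sect. 5).

Several of the tools are borrowed. Sect. 3 combines Margulis's thickening argument with Venkatesh's treatment of twisted horocycle averages [Ve]. The vectors of Sect. 2 are variants of Howe vectors [Ba], used in the spirit of [NV]. For $\mathrm{GL}(2)$, large values of related vectors were studied in [HNS]. The division into large and small values follows the circle method.

We make no statement about generators or relations at a fixed level, and we have not tried to make $m_0$ small.

## 1. Half planes

We use [BB] and [Sa] for the structure theory. The cusp defines a grading $\mathfrak g=\mathfrak u^-\oplus\mathfrak m\oplus\mathfrak u$ over $\mathbb Q$, and opposite maximal $\mathbb Q$-parabolic subgroups $P=MU$, $P^-=MU^-$ with abelian unipotent radicals. The domain is $\mathcal H=\mathfrak u(\mathbb R)+i\Omega$. We write $\Omega^*$ for the open dual cone and $\Omega^*_{\mathbb Q}$ for its rational points, and we put
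$$n=\dim\mathfrak u,\qquad d=\dim G .$$
We regard $G$ as a subgroup of $\mathrm{GL}(\mathfrak g)$. The element $a(s)\in M$ acts on $\mathfrak u^-,\mathfrak m,\mathfrak u$ by $s^{-1},1,s$. We need three standard facts.

**(H1)** The map $M\to\mathrm{GL}(\mathfrak u)$ is a closed embedding, and $\mathfrak u$ is irreducible over $\mathbb Q$. The map $Pg\mapsto\mathrm{Ad}(g^{-1})\mathfrak u$ embeds $P\backslash G$ into a Grassmannian.

**(H2)** On the open cell $\mathfrak u\subset G/P^-$, an element $\xi\in\mathfrak g$ acts by the vector field $D_\xi(w)=\mathrm{pr}_{\mathfrak u}(\mathrm{Ad}(\exp(-w))\xi)$. The map $\xi\mapsto D_\xi$ is injective. The elements of $\mathfrak u,\mathfrak m,\mathfrak u^-$ give homogeneous fields of degrees $0,1,2$.

**(H3)** The group $M(\mathbb Q)$ is dense in $M(\mathbb R)$ and meets every component of $G(\mathbb R)$. The stabilizer of $\Omega$ in $M(\mathbb R)$ is $M(\mathbb R)\cap G(\mathbb R)^+$.

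Fix a graded lattice $L\subset\mathfrak g(\mathbb Q)$ with $[L,L]\subset2L$. A *congruence subgroup* is an arithmetic subgroup of $G^+$ which contains, for some $N$, all elements preserving $L$ and acting trivially on $L/NL$. In the classical cases this means that it contains all matrices of the modular group which are congruent to a scalar modulo some integer. Thus $\Gamma_0(N)$ and the paramodular groups are included. Characters are treated in 7.4.

We admit those weights $k$ for which the usual automorphy factor of weight $k$ is single valued on $G(\mathbb R)^+$. In the examples above all even weights are admitted. Let $M_k\supset S_k$ be the spaces of modular forms and cusp forms of weight $k$ for all congruence subgroups together. We write
$$f=\sum_{\lambda\in\mathfrak u^*(\mathbb Q)}c(f,\lambda)e_\lambda,\qquad e_\lambda(z)=e^{2\pi i\lambda(z)} .$$
A subspace $V\subset M_k$ is *stable* if it is invariant under $G^+$. Its *support* is the set of $\lambda$ such that $c(f,\lambda)\ne0$ for some $f\in V$. A product of spaces means the linear span of the products of their elements.

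We pass to $X=G(\mathbb Q)\backslash G(\mathbb A)$. Fix $z_0\in\mathcal H$. For a stable space $V$, let $\mathbf V$ be the space of functions $\varphi$ on $X$ which are right invariant under an open subgroup of $G(\mathbb A_f)$ and satisfy
$$\varphi(g\kappa)=(\varphi_\kappa|g)(z_0)\quad\text{with }\varphi_\kappa\in V\qquad(g\in G(\mathbb R)^+,\ \kappa\in G(\mathbb A_f)).$$
We write $\varphi^\circ$ for the component at $\kappa=1$. The space $\mathbf V$ is invariant under $G(\mathbb A_f)$. The map $\varphi\mapsto\varphi^\circ$ is onto $V$, as one sees by extension by zero. Cusp forms are bounded on $X$, uniformly Lipschitz for right translation by $G(\mathbb R)^+$, and rapidly decreasing on Siegel sets.

Let $\psi$ be the character of $\mathbb A/\mathbb Q$ which is $e^{2\pi ix}$ on $\mathbb R$. Put $\psi_\lambda(\exp w)=\psi(\lambda(w))$ and
$$W_\lambda(\varphi;g)=\int_{U(\mathbb Q)\backslash U(\mathbb A)}\varphi(ug)\overline{\psi_\lambda(u)}\,du .$$
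Then
$$W_\lambda(\varphi;g)=c(\varphi^\circ,\lambda)\,(e_\lambda|g)(z_0)\qquad(g\in G(\mathbb R)^+).\tag{1}$$
For $\lambda\in\Omega^*$ this function vanishes on the other components of $G(\mathbb R)$, by (H3).

Choose a minimal $\mathbb Q$-parabolic subgroup $P_0\subset P$ and a maximal split torus $A\subset P_0\cap M$. Each simple root $\alpha$ gives a maximal parabolic subgroup $P_\alpha\supset P_0$, with nilradical $\mathfrak n_\alpha$. Let $P=P_{\alpha_0}$. By reduction theory there is a compact set $\mathcal K\subset G(\mathbb A)$ such that every point of $X$ has a representative
$$t\kappa,\qquad t\in A(\mathbb R)^0,\quad\alpha(t)\ge1\text{ for all simple }\alpha,\quad\kappa\in\mathcal K.\tag{2}$$

For a prime $\ell$ we give $\mathfrak g(\mathbb Q_\ell)$ the norm with unit ball $L\otimes\mathbb Z_\ell$, and we use the operator norm on $G(\mathbb Q_\ell)$. Let $B$ be the unit ball of $\mathfrak u(\mathbb Q_\ell)$, with measure one. For $g$ near 1 and $w\in B$ we have
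$$g\exp(w)=\exp(g\cdot w)\beta,\qquad\beta\in P^-(\mathbb Q_\ell),\quad\|\beta-1\|\ll\|g-1\| .$$
The map $w\mapsto g\cdot w$ is a measure preserving bijection of $B$. It is given by the Lie series $\exp(\xi)\cdot w=\sum_r D_\xi^r(w)/r!$, where $D_\xi$ acts as a derivation on the coordinate functions.

For non-zero $s\in\mathbb Z_\ell$, the conjugation $\beta\mapsto a(s)^{-1}\beta a(s)$ does not increase $\|\beta-1\|$. Put $K(\ell^b)=\{g:\|g-1\|\le\ell^{-b}\}$. We conclude that there is a constant $c$ such that every right $K(\ell^b)$-invariant function satisfies
$$\varphi(xg\exp(w)a(s))=\varphi(x\exp(g\cdot w)a(s))\qquad(g\in K(\ell^{b+c}),\ w\in B).\tag{3}$$

## 2. A local construction

A *frame* is a system of $d$ pairs $(\nu_i,w_i)\in\mathfrak u^*(\mathbb Q)\times(L\cap\mathfrak u)$ such that the linear forms
$$\eta_i(\xi)=\nu_i(D_\xi(w_i))$$
are a basis of $\mathfrak g^*$. Note that $\eta_i$ restricts to $\nu_i$ on $\mathfrak u$. If each of the sets $\Sigma_1,\dots,\Sigma_d\subset\mathfrak u^*(\mathbb Q)$ spans $\mathfrak u^*$, then by (H2) we can choose, one pair after the other, a frame with $\nu_i\in\Sigma_i$.

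Fix a prime $\ell$ and put $q=\ell^b$. For $\nu\in\mathfrak u^*(\mathbb Q)$ and $w\in B$ define
$$T_{\nu,w}\varphi(g)=\int_B\varphi\bigl(g\exp(x/q^2)\bigr)\,\psi(-\nu(x)/q^2)\,dv,\qquad x=w+qv .$$
If $\varphi$ is fixed by an open subgroup, this is a finite linear combination of its right translates.

**2.1 Lemma.** *Fix a frame and a compact open subgroup $K\subset G(\mathbb Q_\ell)$. For large $b$ the following holds for right $K$-invariant functions on $G(\mathbb Q_\ell)$.*

a) *If $W_1,\dots,W_d$ are left invariant under one and the same non-trivial unipotent algebraic subgroup, then $\prod_iT_{\nu_i,w_i}W_i=0$.*

b) *There are $10d$ pairs $(\nu_\iota,w_\iota)$, with each $\nu_i$ used ten times, and a neighbourhood $\mathcal N\subset K$ of $1$ in $P^-(\mathbb Q_\ell)$, with this property. If $W_\iota(ug)=\psi_{\nu_\iota}(u)W_\iota(g)$ for $u\in U(\mathbb Q_\ell)$, then $\prod_\iota T_{\nu_\iota,w_\iota}W_\iota$ vanishes outside $U(\mathbb Q_\ell)\mathcal N$ and has the constant value $\prod_\iota W_\iota(1)$ on $\mathcal N$.*

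*Proof.* All implied constants are independent of $b$. Put $a=a(q^2)$, $h=\exp(q\xi)$ and $\tau(\xi)=a^{-1}ha$. For $\xi$ in a bounded set and large $b$, formula (3) gives
$$T_{\nu,w}W(g\tau(\xi))=\int_BW\bigl(g\exp((h\cdot x)/q^2)\bigr)\,\psi(-\nu(x)/q^2)\,dv.\tag{4}$$
There is a lattice $L'\subset\mathfrak g(\mathbb Q_\ell)$, independent of $b$, such that for $\xi\in L'$ the map $h$ preserves $w_i+qB$ and satisfies there
$$\nu_i(h\cdot x-x)\equiv q\,\eta_i(\xi)\pmod{q^2}.$$
Writing $T_i=T_{\nu_i,w_i}$ and changing variables in (4), we get
$$T_iW(g\tau(\xi))=\psi(\eta_i(\xi)/q)\,T_iW(g)\qquad(\xi\in L').\tag{5}$$

a) Suppose that no $T_iW_i(g)$ vanishes. There is a primitive $\xi\in L'$ such that $g\tau(s\xi)g^{-1}$ lies in the unipotent subgroup for all $s\in\mathbb Z_\ell$. By (5), $\eta_i(\xi)\in q\mathbb Z_\ell$ for all $i$. This is impossible for large $b$.

b) Choose $c_1,\dots,c_4\in\mathbb Z_\ell$ with $\sum c_k^2=-1$. We take the pairs $(\nu_i,cw_i)$, where $c$ runs through the list $\pm1,\pm c_1,\dots,\pm c_4$. Over this list $\sum c=\sum c^2=\sum c^3=0$.

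Suppose that the product does not vanish at $g$, and put $g'=aga^{-1}$. Let $Z\in\mathfrak u(\mathbb Q_\ell)$ be such that $\xi=\mathrm{Ad}(g'^{-1})Z\in L'$. Then $g\tau(\xi)=\exp(Z/q)g$. Applying (5) to all $\mathbb Z_\ell$-multiples of $Z$ gives $\eta_i(\xi-Z)\in q\mathbb Z_\ell$ for all $i$. By homogeneity, $\|\xi-Z\|\ll\ell^{-b}\|\xi\|$ for every $Z$. So $\mathrm{Ad}(g'^{-1})$ differs on $\mathfrak u$ from the inclusion by $O(\ell^{-b})$. The two embeddings in (H1) now show that
$$g\in U(\mathbb Q_\ell)\tau(\xi),\qquad\xi\in\mathfrak p^-(\mathbb Q_\ell),\quad\|\xi\|\ll1 .$$

For such $\xi$ we have $h\cdot x-x=qE(x)+O(\ell^{-3b})$, where $E=D_\xi+\frac q2D_\xi^2$. This is a polynomial map of degree at most 3, with bounded coefficients and $E(0)=0$. So (4) yields
$$T_{\nu,w}W(\tau(\xi))=W(1)\,\psi\bigl(\nu(E(w))/q\bigr)\int_B\psi\bigl(\nu(E'(w)v)\bigr)\,dv .$$
The last integral is 0 or 1, and it is 1 for $\xi$ near 0. The phases cancel in the product, because $\sum_cE(cw_i)=0$. We take for $\mathcal N$ the set of those $\tau(\xi)$, with $\xi$ in the above bounded set, for which all the integrals are 1. It lies in $K$ for large $b$. $\square$

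We call a stable space of cusp forms *full* if its support is all of $\Omega^*_{\mathbb Q}$.

**2.2 Proposition.** *A product of $dn$ non-zero stable spaces of positive weights contains a full space.*

*Proof.* We first show that a product $V_1\cdots V_d$ contains a non-zero cusp form. The support of $V_i$ contains a non-zero element and is invariant under $M(\mathbb Q)\cap G^+$. By (H1) it spans $\mathfrak u^*$. So there are a frame and forms $\varphi_i\in\mathbf V_i$ with $c(\varphi_i^\circ,\nu_i)\ne0$. The operator $T_i$, taken at any prime, does not change this coefficient. Hence $\varphi=\prod T_i\varphi_i$ has $\varphi^\circ\ne0$.

Consider the constant term along the centre of the unipotent radical of a maximal $\mathbb Q$-parabolic subgroup. It is multiplicative on holomorphic forms, since their Fourier–Jacobi expansions are supported in a closed convex cone containing no line. It also commutes with $T_i$. By 2.1 a) all these constant terms of $\varphi$ vanish. So $\varphi^\circ$ is a cusp form.

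Now let $V_1,\dots,V_n$ be non-zero stable spaces of cusp forms. Their supports are invariant under positive rational scalars, and by (H3) they are dense in $\Omega^*$. Given $\lambda\in\Omega^*_{\mathbb Q}$, we can therefore find a basis, with $i$-th member in the support of $V_i$, whose open cone contains $\lambda$. After scaling we have $\lambda=\sum\lambda_i$ and $c(f_i,\lambda_i)\ne0$ with $f_i\in V_i$.

Let $\Lambda$ be a lattice containing all Fourier indices of the $f_i$. The partial series of $f_i$ over $\lambda_i+N\Lambda$ is a linear combination of translations of $f_i$, so it lies in $V_i$. Now $\lambda$ has only finitely many decompositions into $n$ elements of $\Lambda\cap\Omega^*$. For large $N$, the product of the partial series therefore has the coefficient $\prod c(f_i,\lambda_i)\ne0$ at $\lambda$. $\square$

## 3. Averages over horospheres

We fix a prime $p$ once and for all. The letters $C,\delta$ denote positive numbers which depend only on $G$ and $p$; they may change from line to line. Implied constants may depend on the modular forms, linear forms and compact sets under consideration. They never depend on $i,j,b,R$ or the variable point.

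Put $a=a(p)\in G(\mathbb Q_p)\subset G(\mathbb A)$ and $N=p^j$. The set $B$ is now taken at $p$. Define
$$\Pi_{\lambda,j}\varphi(x)=\int_B\varphi(x\exp(w/N))\,\psi(-\lambda(w)/N)\,dw .$$
These operators preserve each $\mathbf V$ and do not increase the supremum norm. They satisfy $\Pi_{\lambda,j}\Pi_{\lambda,i}=\Pi_{\lambda,j}$ for $i\le j$. For $x=ya^j$ we have $x\exp(w/N)=y\exp(w)a^j$.

Let $\tilde G$ be the simply connected cover of $G$. Each orbit $\mathcal O$ of $\tilde G(\mathbb A)$ in $X$ has an invariant probability measure. We use the uniform decay of automorphic matrix coefficients ([GMO], Sect. 3, with the dependence on $b$ given by [CHH]), in the following form.

*Let $K^p$ be a compact open subgroup of $G(\mathbb A_f^p)$. If $\Theta\in L^2(\mathcal O)$ has mean zero and is fixed by the inverse image of $K^pK(p^b)$, then*
$$|\langle\exp(w)\Theta,\Theta\rangle|\ll p^{Cb}(1+\|w\|)^{-\delta}\|\Theta\|_2^2\qquad(w\in\mathfrak u(\mathbb Q_p)).$$

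This is uniform in $\mathcal O$, since by (2) every orbit is a translate of the orbit of 1 by an element of $\mathcal K$. Averaging over $w\in p^{-j}B$, we obtain for every $\lambda$
$$\|\Pi_{\lambda,j}\Theta\|_2^2\ll p^{Cb-\delta j}\|\Theta\|_2^2.\tag{6}$$

**3.1 Lemma.** *Let $\varphi$ be a cusp form. For $g\in G(\mathbb R)$ and $\kappa$ in a compact subset of $G(\mathbb A_f)$,*
$$|\Pi_{\lambda,j}\varphi(g\kappa a^j)|\ll\|g\|^Cp^{-\delta j}.$$

*Proof.* Let $i\le j$ and $\Theta=|\Pi_{\lambda,i}\varphi|^2$. The form $\varphi$ has mean zero on every orbit. By (6), the mean of $\Theta$ on every orbit is $O(p^{-\delta i})$. Subtract these means from $\Theta$ to obtain $\Theta_0$, and put
$$\Psi(y)=\int_B\Theta_0(y\exp(w)a^j)\,dw .$$
By the Cauchy–Schwarz inequality,
$$|\Pi_{\lambda,j}\varphi(ya^j)|^2\ll p^{-\delta i}+|\Psi(y)| .$$

Since $\|\exp(w/p^i)\|\le p^{2i}$ for $w\in B$, the function $\Theta_0$ is invariant under a group $K^pK(p^b)$ with $b=4i+O(1)$. By (3) the same is true of $\Psi$. Moreover $\Psi$ is uniformly bounded and uniformly Lipschitz under $G(\mathbb R)^+$. By (6) we have $\|\Psi\|_2^2\ll p^{Ci-\delta j}$ on each orbit.

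Let $y=g\kappa$ and $\rho=|\Psi(y)|$. Then $|\Psi|\ge\rho/2$ on $y\mathcal U$, where $\mathcal U\subset\tilde G(\mathbb A)$ is the product of a real ball of radius $\gg\rho$ and the inverse image of $K^pK(p^b)$. The volume of $\mathcal U$ is $\gg\rho^dp^{-Ci}$. The rational points of $y\mathcal U\mathcal U^{-1}y^{-1}$ have bounded denominators and norm $O(\|g\|^C)$, so there are $O(\|g\|^C)$ of them. Therefore
$$\rho^{d+2}\ll\|g\|^Cp^{Ci-\delta j}.$$
It remains to take $i=\lfloor\varepsilon j\rfloor$ with a small $\varepsilon>0$. $\square$

## 4. Large values

We begin with an exponential integral. For $\xi\in\mathfrak g(\mathbb Q_p)$, let $|\xi|_\lambda$ be the largest absolute value of a coefficient of the polynomial $\lambda(D_\xi(w)-D_\xi(0))$, with respect to a basis of $B$. If $\lambda_1,\dots,\lambda_n$ is a basis of $\mathfrak u^*$, then by (H2)
$$\max_i|\xi|_{\lambda_i}\asymp\mathrm{dist}(\xi,\mathfrak u).\tag{7}$$

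**4.1 Lemma.** *If $\|\xi\|\le p^{-4}$, then*
$$\Bigl|\int_B\psi\bigl(\lambda(\exp(\xi)\cdot w-w)/N\bigr)\,dw\Bigr|\ll(N|\xi|_\lambda)^{-1/2}.$$

*Proof.* We may assume $N|\xi|_\lambda=p^r$ with $r\ge2$. By the Lie series, the argument of $\psi$ is a constant plus $p^{-r}F$, where $F=F_0+p^2F_1$. Here $F_0$ is an integral polynomial of degree at most 2, with no constant term and with a unit coefficient. The series $F_1$ has integral coefficients which tend to zero.

Let $v\in B$. Replace $w$ by $w+p^{\lceil r/2\rceil}sv$ and average over $s\in\mathbb Z_p$. This bounds the integral by the measure of the set where $\partial_vF\equiv0\bmod p^{\lfloor r/2\rfloor}$.

If the quadratic part of $F_0$ is divisible by $p$, then some $\partial_vF$ is a unit everywhere and the set is empty. Otherwise we choose $v$ at which the quadratic part is a unit. Then $|\partial_vF(w+sv)-\partial_vF(w)|_p=|2s|_p$, and the set has measure $O(p^{-r/2})$. $\square$

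Let $\mathbb A^p$ be the adeles without the $p$-component. Put
$$Y=U(\mathbb Q)\backslash\bigl(U(\mathbb Q_p)\times G(\mathbb A^p)\bigr).$$
For $y\in Y$ and $\xi\in\mathfrak p^-(\mathbb Q_p)$ with $p^j\xi$ small, define
$$\pi_j(y,\xi)=y\,a^{-j}\exp(p^j\xi)a^j\in X .$$
The $\mathfrak m$-component of $\xi$ is multiplied here by $p^j$, and the $\mathfrak u^-$-component by $p^{2j}$. So $\pi_j$ locally multiplies measures by $p^{-jd}$, if the Haar measures are suitably normalized.

On a fixed compact set, $\pi_j$ is injective for large $j$. Indeed, an element of $G(\mathbb Q)$ which identifies two points lies in a fixed finite set, and its distance from a compact subset of $U(\mathbb Q_p)$ tends to zero. So it lies in $U(\mathbb Q)$, and we use $U\cap P^-=1$.

A *block* is a sequence of functions
$$s_j=\prod_{i=1}^n\Pi_{\lambda_i,j}\varphi_i,$$
where the $\varphi_i$ are cusp forms and the $\lambda_i$ are a basis of $\mathfrak u^*(\mathbb Q)$.

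**4.2 Proposition.** *There is a number $C_0$, depending only on $G$ and $p$, such that every block satisfies*
$$\mathrm{vol}\{x\in X:|s_j(x)|\ge1/R\}\ll R^{C_0}p^{-jd}\qquad(R\ge1).$$
*For each fixed $R$ there is a compact set $\mathcal C\subset Y\times\mathfrak p^-(\mathbb Q_p)$ such that this set lies in $\pi_j(\mathcal C)$ for all large $j$.*

*Proof.* Let $\varepsilon>0$ be small in terms of $G$ and $p$, and let $R_0$ be large in terms of the block. The estimate is trivial for $R>N^\varepsilon$ if $C_0\ge d/\varepsilon$. So we may assume that $R$ is an integer with $R_0\le R\le N^\varepsilon$.

Let $|s_j(x)|\ge1/R$. Each number $I_i=\Pi_{\lambda_i,j}\varphi_i(x)$ is bounded, hence $|I_i|\gg1/R$ for all $i$. Represent $xa^{-j}$ by $y=t\kappa$ as in (2). Then
$$I_i=\int_BF_i(w)\,\psi(-\lambda_i(w)/N)\,dw,\qquad F_i(w)=\varphi_i(y\exp(w)a^j).$$
Lemma 3.1 shows that $\alpha(t)\ge R^5$ for at least one simple root $\alpha$.

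*First step: only $\alpha_0$ can be so large.* Let $\alpha(t)\ge R^5$. Let $Z$ run through a fixed basis of $\mathfrak n_\alpha(\mathbb Q)$, chosen sufficiently divisible in terms of $\mathcal K$ and the levels. Put $\xi=\mathrm{Ad}(\kappa_p^{-1})Z$.

For $s\in\mathbb Z$, consider $y^{-1}\exp(sZ)y$. Its $p$-component is $\exp(s\xi)$, and its other finite components fix the $\varphi_i$. Its real component is the exponential of a vector of size $O(|s|/\alpha(t))$. Left invariance under $\exp(sZ)$ and formula (3) give
$$F_i(\exp(s\xi)\cdot w)=F_i(w)+O(|s|/\alpha(t)).$$
After a change of variables we obtain
$$I_i=\int_BF_i(w)\,\psi\bigl(-\lambda_i(\exp(s\xi)\cdot w)/N\bigr)\,dw+O(|s|/\alpha(t)).\tag{8}$$
We average over $1\le s\le R^3$ and apply the Cauchy–Schwarz inequality and 4.1. Since $|s|_p\ge R^{-3}$ for $0<s\le R^3$, the result is
$$R^{-2}\ll|I_i|^2\ll R^{-3}+(NR^{-3}|\xi|_{\lambda_i})^{-1/2}.$$
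By (7),
$$\mathrm{dist}(\mathrm{Ad}(\kappa_p^{-1})Z,\mathfrak u)\ll R^7/N.\tag{9}$$

Suppose that $\mathrm{Ad}(g^{-1})\mathfrak n_\alpha\subset\mathfrak u$ for some $g\in G(\mathbb Q_p)$. Taking orthogonal complements for the Killing form gives $g^{-1}P_\alpha g\supset P$. Conjugate parabolic subgroups containing $P_0$ are equal, so $P_\alpha\supset P$ and $\alpha=\alpha_0$. By compactness of $\mathcal K$, the estimate (9) for all $Z$ is therefore possible only for $\alpha=\alpha_0$.

Thus $\alpha(t)<R^5$ for $\alpha\ne\alpha_0$, and (9) holds for $\alpha_0$. By (H1),
$$\kappa_p=\exp(w_0)\,m\exp(\zeta),\qquad\zeta\in\mathfrak u^-(\mathbb Q_p),\quad\|\zeta\|\ll R^7/N,$$
where $w_0\in\mathfrak u(\mathbb Q_p)$ and $m\in M(\mathbb Q_p)$ lie in fixed compact sets.

*Second step: the size of $\alpha_0(t)$.* Define $l\ge0$ by $p^l\le\alpha_0(t)<p^{l+1}$. Then $t=a(p^l)t'$ with $\|t'\|\ll R^C$. For $w\in B$ write $\kappa_p\exp(w)=\exp(w')\beta$, where $w'\in\mathfrak u(\mathbb Q_p)$ and $\beta\in P^-(\mathbb Q_p)$ are bounded.

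Given $r\ge0$, choose $v\in(L\cap\mathfrak u)\otimes\mathbb Z[1/p]$, bounded in $\mathfrak u(\mathbb R)$, with $p^{-r}w'-v\in B$. Multiply $y\exp(w)a^r$ on the left by the rational element $\exp(-v)a(p^{-r})$. The new representative has
$$\text{real component }\ \exp(-v)\,a(p^{l-r})\,t'\kappa_\infty,\qquad p\text{-component }\ \exp(p^{-r}w'-v)\,a^{-r}\beta a^r.\tag{10}$$
Its whole finite part lies in a fixed compact set.

If $l\ge j$, take $r=j$. The points (10) lie in a Siegel set, and rapid decrease gives $|I_i|\ll p^{j-l}$.

If $l\le j$, take $r=l$. We have
$$|I_i|\le\sup_{w\in B}\bigl|\Pi_{\lambda_i,j-l}\varphi_i\bigl((y\exp(w)a^l)a^{j-l}\bigr)\bigr|\ll R^Cp^{-\delta(j-l)}$$
by 3.1. In both cases $p^{|j-l|}\ll R^C$.

Now use (10) with $r=j$ and $w=0$. It gives a representative of $x$ with $p$-component
$$\exp(w_1)\,a^{-j}m\exp(\zeta)a^j,\qquad w_1\in B.\tag{11}$$
Its real component has norm $O(R^C)$, and its other components are bounded.

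*Third step: $m$ is close to a rational point.* Let $s$ be a power of $p$ with $R^8\le s<pR^8$. Let $Z$ belong to the chosen basis of $\mathfrak u(\mathbb Q)$. Since $\xi=\mathrm{Ad}(m^{-1})Z+O(R^7/N)$, we have
$$\lambda_i(\exp(s\xi)\cdot w)\equiv\lambda_i(w)+\theta\pmod{N\mathbb Z_p},\qquad\theta=s\lambda_i(\mathrm{Ad}(m^{-1})Z)\in\mathbb Z_p .$$
Formula (8) and the second step give $|\psi(\theta/N)-1|\ll R^C/N$. So $\theta$ is congruent modulo $N$ to an integer of size $O(R^C)$. Therefore $\mathrm{Ad}(m^{-1})|_{\mathfrak u}$ has $p$-adic distance $O(R^C/N)$ from a rational matrix $E$ whose entries have height $O(R^C)$.

Take finitely many integral polynomials which define the Zariski closure of $M$ in $\mathrm{End}(\mathfrak u)$. Their values at $E$ have height $O(R^C)$ and $p$-adic size $O(R^C/N)$. For small $\varepsilon$ they must vanish. Also $\det E\ne0$, since $m$ is bounded. By (H1), $E=\mathrm{Ad}(\gamma^{-1})|_{\mathfrak u}$ for some $\gamma\in M(\mathbb Q)$ of height $O(R^C)$, and $\|\gamma^{-1}m-1\|\ll R^C/N$.

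Multiply the representative (11) on the left by $\gamma^{-1}$. We find $x=\pi_j((u,g),\xi)$, where $u$ lies in a fixed compact subset of $U(\mathbb Q_p)$ and $\|\xi\|\ll R^C$. The real norms and the denominators of $g^{\pm1}\in G(\mathbb A^p)$ are $O(R^C)$. These conditions define a compact set which is independent of $j$. Its volume is $O(R^C)$, since real norm balls have polynomial volume growth and there are at most $q^C$ lattices between $qL$ and $q^{-1}L$. Both assertions follow. $\square$

## 5. A limit formula

For $\xi\in\mathfrak p^-(\mathbb Q_p)$ put
$$J_\lambda(\xi)=\int_B\psi(\lambda(D_\xi(w)))\,dw .$$
This function is continuous, bounded by 1, and equal to 1 near 0. It satisfies $J_{r\lambda}(\xi)=J_\lambda(r\xi)$ and $J_\lambda(-\xi)=\overline{J_\lambda(\xi)}$.

**5.1 Lemma.** *For fixed $y$ and $\xi$,*
$$\lim_{j\to\infty}\Pi_{\lambda,j}\varphi(\pi_j(y,\xi))=W_\lambda(\varphi;y)\,J_\lambda(\xi).$$

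*Proof.* By (3) and the Lie series, the expression under the limit equals
$$\int_B\varphi\bigl(y\exp(w/N+D_\xi(w))\bigr)\,\psi(-\lambda(w)/N)\,dw$$
for large $j$. The element $y$ commutes with $U(\mathbb Q_p)$. Inserting the absolutely convergent Fourier series, we get
$$\sum_\mu W_\mu(\varphi;y)\int_B\psi\bigl((\mu-\lambda)(w)/N\bigr)\,\psi(\mu(D_\xi(w)))\,dw .$$
For each $\mu\ne\lambda$ the integral vanishes when $j$ is large. $\square$

We fix an integer $e>C_0$.

**5.2 Proposition.** *Let $\sigma_j=\prod_\iota\Pi_{\lambda_\iota,j}\varphi_\iota$ be a product of at least $e$ blocks. Put $\mathcal W=\prod_\iota W_{\lambda_\iota}(\varphi_\iota)$ and $\mathcal J=\prod_\iota J_{\lambda_\iota}$, and assume that $\mathcal W$ is not zero on $Y$. Then $\mathcal W\in L^1(Y)$ and $\mathcal J\in L^1(\mathfrak p^-(\mathbb Q_p))$. For every bounded continuous function $\Theta$ on $X$,*
$$\lim_{j\to\infty}p^{jd}\int_X\Theta\,\overline{\sigma_j}=\int_Y\Theta\,\overline{\mathcal W}\ \cdot\int_{\mathfrak p^-(\mathbb Q_p)}\overline{\mathcal J}.$$

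*Proof.* Let $e'\ge e$ be the number of blocks. A dyadic decomposition and 4.2 give, for each block,
$$\int_{|s_j|<1/R}|s_j|^{e'}\ll R^{C_0-e'}p^{-jd},\qquad\int_X|s_j|^{e'}\ll p^{-jd}.$$
The function $|\sigma_j|$ is at most the sum of the $|s_j|^{e'}$ over the blocks. Hence $p^{jd}\int_X|\sigma_j|$ is bounded. Moreover, given $R$, every sufficiently large compact set $\mathcal C$ has the property that the complement of $\pi_j(\mathcal C)$ contributes $O(R^{C_0-e'})$ to this quantity for large $j$.

On $\pi_j(\mathcal C)$ we use the coordinates $(y,\xi)$, Lemma 5.1 and bounded convergence. This shows first that $\mathcal W\otimes\mathcal J$ is integrable, and so is each of its two non-zero factors. Letting $\mathcal C$ and $R$ grow then gives the formula. $\square$

**5.3 Corollary.** *Let $V_1,\dots,V_{2en}$ be full spaces. One can choose $\varphi_\iota\in\mathbf V_\iota$ and $\lambda_\iota\in\Omega^*_{\mathbb Q}$, forming $2e$ blocks, such that all $c(\varphi_\iota^\circ,\lambda_\iota)$ are non-zero and $\int\mathcal J\ne0$.*

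*Proof.* Take a basis $\lambda_1,\dots,\lambda_n$ in $\Omega^*_{\mathbb Q}$ and put $J=\prod_{i=1}^nJ_{\lambda_i}$. We use this basis in $e$ blocks, and its multiple by a positive integer $r$ in the other $e$ blocks. The forms can be chosen as required because the spaces are full.

By 5.2, applied to the first $e$ blocks, $J^e$ is integrable. Let $r$ tend to $-1$ in $\mathbb Z_p$. By dominated convergence,
$$\int\mathcal J=\int J(\xi)^eJ(r\xi)^e\,d\xi\longrightarrow\int|J|^{2e}>0.\qquad\square$$

## 6. The product theorem

We now prove the theorem of the introduction, with
$$m_0=dn\,(2en+10d+1).$$

**6.1 Theorem.** *Let $V_i\subset M_{k_i}$, $1\le i\le m$, be non-zero stable spaces of positive weights, and let $k=\sum k_i$. If $m\ge m_0$, then $V_1\cdots V_m\supset S_k$.*

*Proof.* After merging factors and applying 2.2, we may assume that there are exactly $2en+10d+1$ spaces and that all of them are full. It suffices to show that the product $\mathbf A$ of the $\mathbf V_i$ equals $\mathbf S_k$.

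Suppose that it does not. The space $\mathbf A$ is invariant under $G(\mathbb A_f)$, and each compact open subgroup has a finite dimensional space of invariants in $\mathbf S_k$. Averaging over such subgroups shows that there is a non-zero $F\in\mathbf S_k$ orthogonal to $\mathbf A$.

We use $2en$ of the spaces for the choice in 5.3. Let $\mathcal W$ be the resulting function, and let $\lambda^0$ be the sum of the linear forms which occur. For $h$ in the product of the remaining spaces we have $\langle F,h\sigma_j\rangle=0$. Proposition 5.2 with $\Theta=F\bar h$ gives
$$\int_YF\,\overline{h\,\mathcal W}=0.\tag{12}$$

Number the remaining spaces $0,1,\dots,10d$. Choose a frame with linear forms in $\Omega^*_{\mathbb Q}$. Let $\nu_1,\dots,\nu_{10d}$ be these forms, each taken ten times. Let $\nu_0\in\Omega^*_{\mathbb Q}$ be arbitrary, and put
$$\mu=\lambda^0+\nu_0+\nu_1+\dots+\nu_{10d}.$$
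In (12) take $h=\prod_i\Pi_{\nu_i,j}\chi_i$, with $\chi_i$ in the $i$-th space, and let $j\to\infty$. We use 5.1 with $\xi=0$ and the integrability of $\mathcal W$. After integrating over $U(\mathbb Q)\backslash U(\mathbb A)$ we obtain
$$\int_{U(\mathbb A^p)\backslash G(\mathbb A^p)}\Xi=0,\qquad\Xi=W_\mu(F)\ \overline{\mathcal W\prod_{i=0}^{10d}W_{\nu_i}(\chi_i)}.\tag{13}$$
This integral converges absolutely, and (13) holds for all choices of the $\chi_i$. We fix a choice with $c(\chi_i^\circ,\nu_i)\ne0$ for all $i$.

Let $S$ be a finite set of primes containing $p$. At each $\ell\in S\setminus\{p\}$ apply the operators of 2.1 b) to $\chi_1,\dots,\chi_{10d}$, with a group $K$ which fixes all the forms involved. In (13) for the new forms, the integration at $\ell$ runs over $\mathcal N$ and contributes only a positive volume. Hence the original function $\Xi$ satisfies
$$\int_{U(\mathbb A^S)\backslash G(\mathbb A^S)}\Xi=0,\tag{14}$$
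where the components in $S$ are set equal to 1.

Choose $S_0\ni p$ such that $\Xi$ is right invariant under the stabilizer $K_\ell$ of $L\otimes\mathbb Z_\ell$ for all $\ell\notin S_0$. Give the image of $K_\ell$ in $U(\mathbb Q_\ell)\backslash G(\mathbb Q_\ell)$ volume one. For $S\supset S_0$, the left side of (14) is the integral of $\Xi$ over the subset of $U(\mathbb A^{S_0})\backslash G(\mathbb A^{S_0})$ defined by
$$g_\ell\in U(\mathbb Q_\ell)K_\ell\qquad(\ell\in S\setminus S_0).$$
These subsets decrease as $S$ exhausts the primes. Dominated convergence gives
$$\int_{U(\mathbb R)\backslash G(\mathbb R)}\Xi=0 .$$

By (1), this integrand is a non-zero constant times $c(F^\circ,\mu)\,|(e_\mu|g)(z_0)|^2$ on $G(\mathbb R)^+$. It vanishes on the other components. So $c(F^\circ,\mu)=0$ for all $\mu$ in a fixed translate of $\Omega^*_{\mathbb Q}$.

The same holds for every $G(\mathbb A_f)$-translate of $F$, and in particular for the forms $F^\circ(rz)$ with $r$ a positive integer. Every element of $\Omega^*_{\mathbb Q}$ has a multiple in the translated cone. Hence $F^\circ=0$. Applying this to all translates of $F$ gives $F=0$, a contradiction. $\square$

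## 7. Octavic theta series and other examples

Let $G$ be the adjoint group of $\mathrm{II}_{2,10}\otimes\mathbb Q$. An octavic theta series is the restriction to $\mathcal H_{10}\subset\mathbb H_{16}$ of a series
$$\sum_{h\in\mathbb Z^{16}}\phi(h)e^{\pi isZ[h]},$$
with $\phi$ periodic and $s>0$ rational [FS2].

**7.1 Theorem.** *For $m\ge m_0$, every cusp form of weight $4m$ on a congruence subgroup of $G^+$ is a homogeneous polynomial of degree $m$ in octavic theta series. The translates of the single series $\vartheta$ suffice. So do the translates of the Borcherds $\Phi$-function.*

*Proof.* Both $\vartheta$ and $\Phi$ are forms of weight 4 on the group of level two [FS2], so 6.1 applies to them. It remains to see that the translates of $\vartheta$ are combinations of octavic theta series.

The modular embedding of [FS2] is a half-spin representation defined over $\mathbb Q$. It induces a homomorphism of the adjoint groups. So an element of $G^+$ acts through a rational symplectic similitude with positive multiplier. Such similitudes preserve the span of the above theta series on $\mathbb H_{16}$. $\square$

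Theorem 6.1 applies in the same way to other distinguished forms.

**7.2 Corollary.** *In each of the following cases, for $m\ge m_0(G)$, all cusp forms of the stated weight on all congruence subgroups are polynomials of degree $m$ in the translates of the stated form.*

a) *Weight $12m$ and the elliptic cusp form $\Delta$.*

b) *Weight $12m$ and the Borcherds product $\Phi_{12}$ of the lattice $\mathrm{II}_{2,26}$* [Bo].

c) *Weight $4m$ and Kim's singular form on the 27-dimensional exceptional domain* [Ki].

**7.3 Corollary.** *Let $\mathcal A\ne\mathbb C$ be a graded subalgebra of $\bigoplus M_k$ which is invariant under $G^+$. Then $\mathcal A_k\supset S_k$ for all sufficiently large $k$ in the group generated by the weights occurring in $\mathcal A$.*

*Proof.* Such a $k$ is a sum of at least $m_0$ positive weights which occur in $\mathcal A$. $\square$

Finally we allow rational weights and multiplier systems of finite order. We say that two non-zero forms have the same *type* if their quotient transforms with trivial multiplier under some congruence subgroup. We enlarge $m_0$ so that the Poincaré series of the functions $e_\mu$, $\mu\in\Omega^*_{\mathbb Q}$, converge absolutely and are integrable in the weights $k$ of 6.1.

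**7.4 Proposition.** *Let $V_1,\dots,V_m$ and $k$ be as in 6.1. Let $h\ne0$ be a cusp form of weight $l$ with a multiplier system on a congruence subgroup. Assume that $h(r^2z+b)$ has the type of $h$ for all $r\in\mathbb Q^\times$ and $b\in\mathfrak u(\mathbb Q)$. Then every cusp form of weight $k+l$ which has the type of $h$ lies in $\sum_{g\in G^+}V_1\cdots V_m\cdot(h|g)$.*

*Proof.* Let $\mathcal S$ be the space of these cusp forms. Let $H$ be the span of those translates of $h$ which have the type of $h$. By 6.1 we must show $S_kH=\mathcal S$. Both spaces are invariant under the group of $h$. If they differ, then averaging over its congruence subgroups gives a non-zero $F\in\mathcal S$ orthogonal to $S_kH$.

Let $h'\in H$ and $c(h',\nu)\ne0$. Let $h'_N\in H$ be the partial series over $\nu+N\Lambda$, as in 2.2. Its invariant supremum norm is at most that of $h'$. The form $F$ is orthogonal to the product of $h'_N$ with the weight $k$ Poincaré series of $e_\mu$, for a sufficiently small congruence subgroup.

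Unfold this scalar product and let $N\to\infty$. Dominated convergence gives $c(F,\mu+\nu)=0$ for all $\mu\in\Omega^*_{\mathbb Q}$. Since $\nu$ can be replaced by $r^2\nu$ with small $r$, all coefficients of $F$ vanish, a contradiction. $\square$

The hypothesis on $h$ holds, for instance, for an elliptic or Siegel cusp form of integral weight on $\Gamma_0(N)$ with a Dirichlet character $\chi$. So a single additional factor yields the cusp forms with character $\chi$ at all levels.
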